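\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newcommand{\cond}{\operatorname{cond}}
\newcommand{\la}{\lessapprox}
\title{Arithmetic progressions on average beyond the square root}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Bombieri--Vinogradov theorem, whether for primes, smooth numbers or general convolutions, controls the worst residue class to each modulus up to about $x^{1/2}$. The known ways past $x^{1/2}$ for these sequences either fix the class or need the modulus to factorise. We prove a Bombieri--Vinogradov theorem for smooth numbers to level $x^{1/2+1/286-\epsilon}$, with absolute values, the maximum over classes and all moduli. We do the same for the convolution of any two bounded sequences of suitable lengths, the longer satisfying a Siegel--Walfisz condition. The proofs are unconditional, and work by putting a fourth moment in place of the Barban--Davenport--Halberstam variance.
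\end{abstract}

\section{- \hspace{3mm}Introduction}

Let $\gamma$ be a sequence supported on $[1,x]$ and for $(a,q)=1$ define
\[ E_\gamma(q,a):=\sum_{n\equiv a\,(q)}\gamma(n)-\frac1{\phi(q)}\sum_{(n,q)=1}\gamma(n).\]
Call a sequence $\beta$ on $[1,N]$ \emph{Siegel--Walfisz} if, for every $B>0$, we have $\sum_n\beta(n)\chi(n)\ll_B\tau(q)^{O(1)}N(\log N)^{-B}$ for all non-principal $\chi$ mod $q$ of conductor at most $(\log N)^B$, the $O(1)$ being independent of $B$. The Elliott--Halberstam conjecture and its extension in \cite{bfi} predict that
\begin{equation}\label{eh}
\sum_{q\le Q}\max_{(a,q)=1}|E_\gamma(q,a)|\ll_A\frac{x}{(\log x)^A}
\end{equation}
for $Q\le x^{1-\epsilon}$. Here $\gamma$ is the indicator function of the primes, or a Dirichlet convolution $\alpha\star\beta$ of bounded sequences of lengths at least $x^\epsilon$ with $\beta$ Siegel--Walfisz. The same is expected of the smooth numbers. The large sieve gives \eqref{eh} for $Q\le x^{1/2-\epsilon}$ (for smooth numbers see Granville \cite{granville} and Harper \cite{harper}), and the bounds supplied by the generalised Riemann hypothesis also stop at $x^{1/2}$.

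Larger moduli have been reached by giving something up. If $a$ is the same integer for every $q$ then the dispersion method applies, as in \cite{bfi}. For smooth numbers it gives the exponent $3/5$ of Fouvry--Tenenbaum \cite{ft} and Drappeau \cite{drappeau}, and the exponents $66/107$ and $5/8$ of Pascadi \cite{pascadi,pascadi2}; Yang \cite{yang} allows this one integer to be as large as $x$. If instead $q$ has a factor of convenient size then the class may vary, to some extent in the work of Zhang \cite{zhang} and Polymath \cite{polymath}, and freely in that of Maynard \cite{maynard}, whose Proposition 5.1 is the closest result to ours. Divisor functions can be treated one modulus at a time because their variables carry no coefficients \cite{fi}. But for general convolutions or for smooth numbers we know of no earlier case of \eqref{eh}, as it stands, with $Q=x^{1/2+\delta}$, nor of any case with $q$ restricted to the primes.

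The obstacle can be phrased in terms of moments. Suppose $\alpha,\beta$ have lengths $M<Q<N$ with $MN=x$. If $\alpha\star\beta$ is biased in a class $a_q$ mod $q$ then $\beta$ is biased in many of the classes $a_q\overline m$ with $m\le M$, and these are a proportion $M/Q$ of all classes. The Barban--Davenport--Halberstam variance allows a proportion $Q/N$ of biased classes, so it gives a contradiction only when $Q^2<x$. To do better we need a higher moment. For the primes the third moment was studied by Hooley \cite{hooley} and Parry \cite{parry}, and \cite{parry} names the fourth as the real aim. A fourth moment of the expected size would lower $Q/N$ to $(Q/N)^2$. For general $\beta$ this is false, as $\beta(n)=e(\theta n)$ shows. We prove that the part of $\beta$ responsible for its failure cannot tell the classes $a_q\overline m$ from the others.

Write $q\sim Q$ for $Q<q\le2Q$, and let $\Psi(x,y)$ count the $y$-smooth integers up to $x$, that is, those with no prime factor above $y$. Our results are as follows.

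\begin{theorem}\label{smooth}
For any $A,\epsilon>0$ there is a $C>0$ with the following property. Let $\gamma$ be the indicator function of the $y$-smooth integers up to $x$, and suppose
\[ y\ge(\log x)^C,\qquad Q\ge x^{1/2},\qquad Q^{143}y^{14}\le x^{72-\epsilon}.\]
Then
\[ \sum_{q\le Q}\max_{(a,q)=1}|E_\gamma(q,a)|\ll_{A,\epsilon}\frac{\Psi(x,y)}{(\log x)^A}.\]
\end{theorem}

So the exponent of distribution exceeds $1/2$ as soon as $y\le x^{1/29}$, and for $y=x^{o(1)}$ it can be anything below $72/143=1/2+1/286$.

\begin{theorem}\label{bilinear}
Let $\epsilon>0$, $Q\in\mathbb N$ and $M,N\ge2$. Put $x:=MN$ and $R:=\lceil Q^2/x\rceil$, and suppose
\begin{equation}\label{range}
QR^2x^\epsilon\le N\le Q^{15/14}R^{-22/7}x^{-\epsilon}.
\end{equation}
Let $\alpha,\beta$ be complex sequences bounded by $1$ and supported on $[1,M]$ and $[1,N]$ respectively. Then
\begin{equation}\label{thin}
\sum_{q\sim Q}\max_{(a,q)=1}\sum_{\substack{m\le M\\(m,q)=1}}|E_\beta(q,a\overline m)|^2\ll_\epsilon\frac MQ\Bigg(\log x\sum_{q\sim Q}\sum_{\substack{b=1\\(b,q)=1}}^q|E_\beta(q,b)|^2+\frac{N^2}{x^{\epsilon/11}}\Bigg).
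\end{equation}
If $\beta$ is Siegel--Walfisz then, for any $A>0$,
\begin{equation}\label{bv}
\sum_{q\sim Q}\max_{(a,q)=1}|E_{\alpha\star\beta}(q,a)|\ll_{A,\epsilon}\frac x{(\log x)^A}.
\end{equation}
\end{theorem}

For $Q=x^{1/2+\varpi}$ with $0\le\varpi<1/286$, the range \eqref{range} is essentially
\[ x^{1/2+5\varpi}<N<x^{15/28-73\varpi/14}.\]
When $\beta$ is the indicator function of the primes, \eqref{thin} is a Barban--Davenport--Halberstam theorem which uses only $M$ classes to each modulus, where $M$ may be a power smaller than $Q^2/N$.

\begin{corollary}
Let $A,\epsilon>0$. For all but $O_{A,\epsilon}(Q/(\log Q)^A)$ moduli $q\sim Q$, every reduced class mod $q$ contains a product of two primes $p_1p_2\le q^{2-1/72+\epsilon}$.
\end{corollary}

We do not obtain \eqref{eh} for the primes themselves, since \eqref{range} is too narrow for the usual combinatorial identities. The exponents have not been optimised.

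We now set up the proof. It borrows dual functions and transference from Green and Tao \cite{gt} and Gowers \cite{gowers}. The higher order uniformity of $e(\overline n/q)$ goes back to Fouvry, Kowalski and Michel \cite{fkm}, though all we need is Weil's bound. We follow \cite{drappeau} in setting aside the characters of small conductor.

Assume the hypotheses of Theorem \ref{bilinear}, with $x$ large. Implied constants may depend on $\epsilon$ and $A$, and $Y\la Z$ means $Y\ll_\eta x^\eta Z$ for every $\eta>0$. The \emph{weight} of a linear combination is the sum of the absolute values of its coefficients. Let
\[ h:=\lceil N/Q\rceil,\qquad X:=Qh,\qquad H:=Rh,\qquad V:=x^{\epsilon/5},\qquad T:=R^2V^3,\qquad\lambda:=RV,\]
so that $N\le X\le2N$, and \eqref{range} gives
\begin{equation}\label{sizes}
T\le h,\qquad h^{14}R^{44}V^{61}\le Q,\qquad\lambda^2/T=1/V.
\end{equation}
Let $I:=\{1,\dots,X\}$. For $f$ supported on $I$, and for $\Phi(q,n)$ of period $q$ in $n$, write
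\[ \|f\|_p^p:=\frac1X\sum_n|f(n)|^p,\qquad F_f(q,n):=\frac1h\sum_{n'\equiv n\,(q)}f(n'),\qquad\langle\Phi\rangle:=\frac1{Q^2}\sum_{q\sim Q}\sum_{b=1}^q\Phi(q,b).\]
A class mod $q\sim Q$ meets $I$ at most $h$ times, so $|F_\beta|\le1$. With $\hat\beta(\theta):=X^{-1}\sum_n\beta(n)e(-n\theta)$ let
\[ P(q,n):=\frac Qq\sum_{\substack{r|q\\r\le T}}\ \sideset{}{^*}\sum_{c\,(r)}\hat\beta(c/r)e(cn/r),\qquad G:=F_\beta-P,\]
the star restricting to reduced classes. Without the condition $r\le T$ this formula for $P$ would give $F_\beta$. The $c$-sum is $X^{-1}\sum_{n'}\beta(n')c_r(n-n')$, and the Ramanujan sum satisfies $|c_r(k)|\le(k,r)$, so the $c$-sum is $\ll\tau(r)$. From this, Parseval's identity and the additive large sieve \cite[Chapter 7]{ik},
\begin{equation}\label{G}
G\la1,\qquad\langle|G|^2\rangle\le\sum_{T<r\le2Q}\frac2r\sideset{}{^*}\sum_{c\,(r)}|\hat\beta(c/r)|^2\ll\frac1T+\frac QX\ll\frac1T.
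\end{equation}
The large sieve and Cauchy--Schwarz also give
\begin{equation}\label{P}
\sum_{r\le T}\sideset{}{^*}\sum_{c\,(r)}|\hat\beta(c/r)|\ll T.
\end{equation}

Let $\mathcal Q$ be the set of $q\sim Q$ whose squarefull part is at most $V$. Fix any reduced classes $a_q$ mod $q$ and any real $m_0$, and define the thin average
\[ [\Phi]:=\frac H{Q^2}\sum_{q\in\mathcal Q}\ \sum_{\substack{|m-m_0|\le Q/2H\\(m,q)=1}}\Phi(q,a_q\overline m).\]
Then $[1]\ll1$, and $[\Phi]\le H\langle\Phi\rangle$ for $\Phi\ge0$. In \S2 we deduce all our results from the bound
\begin{equation}\label{key}
[\,|G|^2\,]\la V^{-1/2},
\end{equation}
which is uniform in $a_q$ and $m_0$.

This bound has two ingredients. For any $f:\mathbb Z\to\mathbb C$ let
\[ F'_f(d,n):=\frac1h\sum_{0<|l|<h}f(n+ld).\]
A \emph{dual function} is a function of the form
\[ u(n)=1_J(n)\,\frac1Q\sum_{d\sim Q}e(\theta n+\theta'd)F'_{f_1}(d,n)F'_{f_2}(d,n)F'_{f_3}(d,n),\]
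where $J$ is an interval of at most $X$ integers, $\theta,\theta'\in\mathbb R$, $|f_1|,|f_2|\le1$ and $\sum_n|f_3(n)|^2\le X$. For any function $u$ let $\|u\|_*$ be the infimum of the weights of the finite linear combinations of dual functions that equal $u$. It is unchanged by translating or conjugating $u$. Any of the three factors $F'$ may be omitted at the cost of a constant: take $f_1$ or $f_2$ to be $1$, or take $f_3$ to be $5^{-1/2}$ within distance $2X$ of $J$ and $0$ elsewhere. In particular $\|1_J(n)e(\theta n)\|_*\ll1$. Put
\begin{equation}\label{calE}
\mathcal E:=Hh^{1/2}(V/Q)^{1/4},\qquad\text{so that}\qquad(HVT^2)^2\mathcal E=\left(\frac{h^{14}R^{44}V^{57}}Q\right)^{1/4}\le\frac1V.
\end{equation}

In \S3 we show that on dual functions the thin average is controlled by the full one. Precisely, if $u,u'$ and $u_q$ (for $q\sim Q$) are supported on $I$, with $uu'\ge0$, and if $\Phi(q,n):=|F_{u_q}(q,n)|^2$, then
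\begin{equation}\label{transfer}
[\Phi]\la\langle\Phi\rangle+\mathcal E\max_q\|u_q\|_*^2,\qquad[F_{uu'}]\la\|uu'\|_1+\mathcal E\|u\|_*\|u'\|_*.
\end{equation}
In \S4 we find $f,g,z$ and $W\ge0$, all supported on $I$, with $\beta=f+g+z$ and
\begin{equation}\label{split}
\begin{gathered}
\langle|G|^2|F_f|^2\rangle\ll\frac1{HV},\\
\|g\|_*\la HVT^2,\qquad\|g\|_2^2\la\lambda,\qquad\langle|F_g-P|^2\rangle\la\frac1V,\\
|z|\la(\lambda W)^{1/2}|g|+\lambda W^{1/2},\qquad\|W\|_1\ll\frac1T,\qquad\|W\|_*\la T^2.
\end{gathered}
\end{equation}
The first line of \eqref{split} is our fourth moment.

Let us check that \eqref{transfer} and \eqref{split} imply \eqref{key}. Since $G=F_f+(F_g-P)+F_z$ and $G\la1$,
\[ [\,|G|^2\,]\la[\,|GF_f|\,]+[\,|F_g-P|\,]+[F_{|z|}].\]
By Cauchy--Schwarz the first term is $\ll(H\langle|GF_f|^2\rangle)^{1/2}\ll V^{-1/2}$.

For the second, let $p_q(n):=hP(q,n)/\lfloor X/q\rfloor$ for $1\le n\le q\lfloor X/q\rfloor$, and $p_q(n):=0$ otherwise. Then $F_{p_q}(q,n)=P(q,n)$, and $\|p_q\|_*\ll T$ by \eqref{P}. So \eqref{transfer} with $u_q=g-p_q$, together with \eqref{calE}, gives $[\,|F_g-P|^2\,]\la1/V$. Hence the second term is $\la V^{-1/2}$.

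For the third, \eqref{transfer} with $(u,u')=(g,\overline g)$ and $(W,1_I)$ gives $[F_{|g|^2}]\la\lambda$ and $[F_W]\la1/T$. The functional $u\mapsto[F_u]$ is positive, so by Cauchy--Schwarz $[F_{|z|}]\la\lambda T^{-1/2}=V^{-1/2}$. This gives \eqref{key}.

\section{- \hspace{3mm}Proof that \eqref{key} $\implies$ our theorems}

For $D\ge1$ let
\[ E^D_\gamma(q,a):=\frac1{\phi(q)}\sum_{\substack{\chi\,(q)\\\cond\chi>D}}\overline\chi(a)\sum_n\gamma(n)\chi(n),\]
so that $E^1_\gamma=E_\gamma$, and let
\[ \mathcal V^D:=\sum_{q\sim Q}\sideset{}{^*}\sum_{b\,(q)}|E^D_\beta(q,b)|^2=\sum_{q\sim Q}\frac1{\phi(q)}\sum_{\substack{\chi\,(q)\\\cond\chi>D}}\Big|\sum_n\beta(n)\chi(n)\Big|^2.\]
If $\chi$ mod $q=rs$ is induced by the primitive character $\chi^*$ mod $r$ then $\chi(n)=\chi^*(n)1_{(n,s)=1}$. Applying the multiplicative large sieve \cite[Theorem 7.13]{ik} for each $s\le2Q/S$, we get
\begin{equation}\label{ls}
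\sum_{q\sim Q}\frac1{\phi(q)}\sum_{\substack{\chi\,(q)\\\cond\chi\sim S}}\Big|\sum_n\beta(n)\chi(n)\Big|^2\ll\Big(S+\frac NS\Big)N\log2Q.
\end{equation}
This holds for all $Q,S,N\ge1$, with no need for \eqref{range}. Summing dyadically,
\begin{equation}\label{VD}
\mathcal V^D\ll(QN+N^2/D)\log x.
\end{equation}

\medskip\noindent\emph{Theorem \ref{bilinear}.} Let $1\le D\le x^{\epsilon/11}$, so $D\le T$, and let the $a_q$ be any reduced classes. Sums over $m$ are restricted to $(m,q)=1$. As $Q/H\le M$, we can cover $[1,M]$ by $O(MH/Q)$ intervals of length $Q/H$ and apply \eqref{key} to each. There are $O(QV^{-1/2})$ moduli $q\sim Q$ outside $\mathcal Q$, and for them we use $G\la1$. Hence
\begin{equation}\label{minor}
\sum_{q\sim Q}\sum_{m\le M}|hG(q,a_q\overline m)|^2\la h^2MQV^{-1/2}\ll\frac MQN^2x^{-\epsilon/10}.
\end{equation}
On reduced classes $b$ the difference
\[ Z_q(b):=E^D_\beta(q,b)-hG(q,b)=hP(q,b)-\frac1{\phi(q)}\sum_{\cond\chi\le D}\overline\chi(b)\sum_n\beta(n)\chi(n)\]
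is a linear combination $\sum c_\chi\chi(b)$ of characters mod $q$ of conductor at most $T$. This is because $P(q,\cdot)$ is a sum of functions with periods $r|q$, $r\le T$. By \eqref{sizes} we have $T^2\le Q/H\le M$, so the dual form of the large sieve gives
\[ \sum_{m\le M}|Z_q(a_q\overline m)|^2\ll M\sum_\chi|c_\chi|^2=\frac M{\phi(q)}\sideset{}{^*}\sum_{b\,(q)}|Z_q(b)|^2.\]
By \eqref{G}, the sum of the right side over $q\sim Q$ is $\ll(M/Q)(\mathcal V^D+N^2/T)\log x$. With \eqref{minor} this shows
\begin{equation}\label{thinD}
\sum_{q\sim Q}\max_{(a,q)=1}\sum_{m\le M}|E^D_\beta(q,a\overline m)|^2\ll\frac MQ\big(\mathcal V^D\log x+N^2x^{-\epsilon/11}\big),
\end{equation}
and the case $D=1$ is \eqref{thin}. Since $E^D_{\alpha\star\beta}(q,a)=\sum_m\alpha(m)E^D_\beta(q,a\overline m)$, Cauchy--Schwarz turns \eqref{thinD} into
\begin{equation}\label{bvD}
\sum_{q\sim Q}\max_{(a,q)=1}|E^D_{\alpha\star\beta}(q,a)|\ll M(\mathcal V^D\log x)^{1/2}+x^{1-\epsilon/22}.
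\end{equation}
By \eqref{VD} and $Q\le Nx^{-\epsilon}$, the right side is always $\la xD^{-1/2}$.

Now suppose $\beta$ is Siegel--Walfisz, and let $L:=(\log N)^B$. Each $q$ has at most $L^2$ characters with $1<\cond\chi\le L$, and for these $\sum_n\beta(n)\chi(n)\ll\tau(q)^{O(1)}N/L^2$. Using \eqref{VD} for the other characters gives $\mathcal V^1\ll N^2(\log x)^{O(1)}/L$. As $\log N\gg\log x$, taking $B$ large and $D=1$ in \eqref{bvD} proves \eqref{bv}.

\medskip\noindent\emph{The corollary.} We may assume $\epsilon<1/72$ and $Q$ is large. Take $x:=Q^{143/72+\epsilon}$, $N:=QR^2x^\epsilon$ and $M:=x/N$. Then $Q^{143}\le x^{72-36\epsilon}$, so \eqref{range} holds. Let $\alpha,\beta$ be the indicator functions of the primes up to $M$ and $N$. If a reduced class $a$ mod $q\sim Q$ contains no $p_1p_2\le x$ then $|E_{\alpha\star\beta}(q,a)|\gg x/(Q\log^2x)$. Now apply \eqref{bv}.

\medskip\noindent\emph{Theorem \ref{smooth}.} Let $x,y,Q,\gamma,\epsilon$ now be as in that theorem, with $x$ large, and let $\epsilon_1:=\epsilon/100$. We need the following result, due essentially to Harper \cite{harper}; see \cite[Lemme 5]{drappeau} or \cite[Lemma 3.2]{pascadi}. There are absolute constants $c,C_0>0$ such that, for $(\log x)^{C_0}\le y\le x$,
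\begin{equation}\label{harper}
\sum_{q\le x}\frac1{\phi(q)}\sum_{\substack{\chi\,(q)\\1<\cond\chi\le x^c}}\Big|\sum_n\gamma(n)\chi(n)\Big|\ll_A\Psi(x,y)\big((\log x)^{-A}+y^{-c}\big).
\end{equation}
Put $\delta:=\min(c,\epsilon_1/11)$ and $D:=x^\delta$. Since $\Psi(x,(\log x)^C)=x^{1-1/C+o(1)}$ and we may take $C$ large, \eqref{harper} reduces the theorem to
\begin{equation}\label{goal}
\sum_{q\le Q}\max_{(a,q)=1}|E^D_\gamma(q,a)|\la x^{1-\delta/2}.
\end{equation}
Let $N_1:=Q^5x^{-2+2\epsilon_1}$. The hypotheses give
\begin{equation}\label{N1}
x^{1/2}\le N_1\le2yN_1\le x^{22/7-5\epsilon_1}Q^{-73/14}\le x^{15/28}.
\end{equation}
The integers up to $N_1$ contribute $\la N_1D^2+Q$ to \eqref{goal}, which is negligible.

Let $P^+$ and $P^-$ denote the largest and smallest prime factor, with $P^+(1)=1$. Take a $y$-smooth integer exceeding $N_1$, and multiply its prime factors together in decreasing order until the product passes $N_1$. This shows that it is uniquely of the form $mn$ with
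\[ P^+(n)\le y,\qquad N_1<n\le N_1P^-(n),\qquad P^+(m)\le P^-(n).\]
Split $n$ into ranges $(N/2,N]$ with $N_1\le N\le2yN_1$, so that $m\le M:=2x/N$. Two conditions link $m$ to $n$, namely $m\le\lfloor x/n\rfloor$ and $P^+(m)\le P^-(n)$. Each is removed at the cost of a factor $O(\log x)$ by the identity
\[ 1_{k\le k'}=\int_0^1e\big(\theta(k'-k)\big)\sum_{0\le j\le2x}e(-j\theta)\,d\theta\qquad(k,k'\in\mathbb Z\cap[0,2x]).\]
So it is enough to show
\begin{equation}\label{piece}
\sum_{q\sim Q'}\max_{(a,q)=1}|E^D_{\alpha\star\beta}(q,a)|\la x^{1-\delta/2}
\end{equation}
for powers of two $Q'\le Q$ and for any $\alpha,\beta$ bounded by $1$ and supported on $[1,M]$ and $[1,N]$.

If $Q'\le x^{1/2-\epsilon_1}$, split the conductors into dyadic ranges and apply Cauchy--Schwarz and \eqref{ls} to each. The left side of \eqref{piece} is then $\la x^{1/2}(Q'+M^{1/2}+N^{1/2})+x/D$, which is acceptable by \eqref{N1}.

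If $x^{1/2-\epsilon_1}<Q'\le Q$, put $R':=\lceil Q'^2/2x\rceil$. Considering $Q'\le x^{1/2}$ and $Q'>x^{1/2}$ separately, we have
\[ Q'R'^2\ll Q^5x^{-2},\qquad Q'^{15/14}R'^{-22/7}\gg x^{22/7-2\epsilon_1}Q^{-73/14}.\]
So by \eqref{N1} the condition \eqref{range} holds with $(2x,Q',\epsilon_1)$ in place of $(x,Q,\epsilon)$. Now \eqref{piece} follows from \eqref{bvD} and the sentence after it.

\section{- \hspace{3mm}Proof of \eqref{transfer}}

We return to the notation of \S1. For $q\in\mathcal Q$ and an integer $k\ne0$ let
\[ \psi(n)=\psi_{q,k}(n):=1_{(n,q)=1}\,e(ka_q\overline n/q).\]
We will show that, for any $u,u'$,
\begin{equation}\label{dual}
\frac1X\Big|\sum_n\psi(n)u(n)u'(n)\Big|\la h^{1/2}\Big(\frac{V(k,q)}Q\Big)^{1/4}\|u\|_*\|u'\|_*.
\end{equation}
First we see why this is enough. The Fej\'er kernel $\sum_{|k|<H}(1-|k|/H)e(kt)$ is non-negative, and is $\gg H$ for $|t|\le1/2H$. Taking $t=(a_q\overline b-m_0)/q$ gives, for any $\Phi\ge0$,
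\[ [\Phi]\ll\langle\Phi\rangle+\frac1Q\sum_{q\in\mathcal Q}\sum_{0<|k|<H}\Big|\frac1Q\sum_{b=1}^q\psi_{q,k}(b)\Phi(q,b)\Big|.\]
For $\Phi=|F_{u_q}|^2$ and $\Phi=F_{uu'}$ the expression inside the absolute values is respectively
\[ \frac1h\sum_{|j|<h}\frac1X\sum_n\psi(n)u_q(n)\overline{u_q(n+jq)}\qquad\text{and}\qquad\frac1X\sum_n\psi(n)u(n)u'(n).\]
Since $\sum_{0<|k|<H}(k,q)\le2H\tau(q)$ and $\langle F_{uu'}\rangle=\|uu'\|_1$, we get \eqref{transfer} from \eqref{dual}.

The arithmetic input to \eqref{dual} concerns $\psi_s(n):=\psi(n+s)\overline{\psi(n)}$. Weil's bound for rational functions (see \cite{bombieri}) says that, for a prime $p\nmid cs$ and any $r$,
\[ \sum_{\substack{n\,(p)\\n\not\equiv0,-s}}e\Big(\frac{c(\overline{n+s}-\overline n)+rn}p\Big)\ll p^{1/2},\]
with an absolute constant. By the Chinese remainder theorem, $\sum_{n\,(q)}\psi_s(n)e(-rn/q)$ is a product of sums of this shape for the primes $p\|q$, and of one sum modulo the squarefull part of $q$. We bound this last sum trivially, and likewise those with $p|ks$. Then for all integers $r,s$
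\begin{equation}\label{weil}
\frac1q\Big|\sum_{n\,(q)}\psi_s(n)e(-rn/q)\Big|\la\Big(\frac{V(ks,q)}Q\Big)^{1/2}.
\end{equation}
Let $U:=\lfloor Q/9h\rfloor$, so $Q^{1/2}\le U\le q$ by \eqref{sizes}. If $|c(t)|\le1$ and $A_1\in\mathbb Z$ then by orthogonality
\[ \sum_{r\,(q)}\Big|\sum_{t\le U}c(t)e(rA_1t/q)\Big|^2\le qU(A_1,q).\]
Expand $\psi_s$ in additive characters and use this, \eqref{weil} and Cauchy--Schwarz. For $|c|,|c'|\le1$ and any integers $n,A_1,A_2$ we get
\begin{equation}\label{bil}
\sum_{t_1,t_2\le U}\psi_s(n+A_1t_1+A_2t_2)c(t_1)c'(t_2)\la U\big(QV(ks,q)(A_1,q)(A_2,q)\big)^{1/2}.
\end{equation}

In proving \eqref{dual} we may assume that $u,u'$ are dual functions, built from $J,f_i$ and $J',f_i'$. Write $\mathbf n=(n,d,d')$ and $\mathcal B:=(J\cap J')\times(Q,2Q]^2$. Opening up the six factors $F'$ gives
\begin{equation}\label{open}
\frac1X\sum_n\psi(n)u(n)u'(n)=\frac1{h^6}\sum_{\mathbf l}S_{\mathbf l},\qquad S_{\mathbf l}:=\frac1{XQ^2}\sum_{\mathbf n\in\mathcal B}\psi(n)e(\boldsymbol\theta\cdot\mathbf n)\prod_{i=1}^3\omega_i(\mathbf n),
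\end{equation}
for some $\boldsymbol\theta\in\mathbb R^3$. Here $\mathbf l=(l_i,l_i')_{i\le3}$ has $0<|l_i|,|l_i'|<h$, and
\[ \omega_i(\mathbf n):=f_i(n+l_id)f_i'(n+l_i'd').\]
The function $\omega_i$ is invariant under translation by
\[ \mathbf v_i:=(A_i,-l_i',-l_i),\qquad A_i:=l_il_i'.\]
For $j=1,2$ let $\mathcal B_j$ be $\mathcal B$ widened at both ends, by $jX/3$ in the first coordinate and by $jQ/3$ in the other two. These boxes contain $O(XQ^2)$ integer points, all with $d,d'>0$.

In $S_{\mathbf l}$ replace $\mathbf n$ by $\mathbf n+t_1\mathbf v_1+t_2\mathbf v_2+t_3\mathbf v_3$ and average over $1\le t_1,t_2,t_3\le U$. The new $\mathbf n$ may be summed over $\mathcal B_1$, with the factor $1_{\mathcal B}$ evaluated at the shifted point. That point lies in $\mathcal B_2$, on which $1_{\mathcal B}$ is a combination of linear phases of weight $O(\log^3x)$, by finite Fourier expansion in each coordinate. A linear phase splits into functions of the single variables $t_i$. So, for one choice of phase,
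\begin{gather*}
S_{\mathbf l}\la\frac1{XQ^2}\sum_{\mathbf n\in\mathcal B_1}|Y(\mathbf n)|,\\
Y(\mathbf n):=\frac1{U^3}\sum_{t_1,t_2,t_3\le U}\psi(n+A_1t_1+A_2t_2+A_3t_3)\,b_1(t_2,t_3)b_2(t_1,t_3)b_3(t_1,t_2).
\end{gather*}
The $b_i$ depend on $\mathbf n$, with $|b_1|,|b_2|\le1$ and $b_3(t_1,t_2)=\omega_3(\mathbf n+t_1\mathbf v_1+t_2\mathbf v_2)$.

Apply Cauchy--Schwarz in $t_1,t_2$ and expand the square. For each pair $t_3,t_3'$ the sum over $t_1,t_2$ is of the form \eqref{bil}, with $s=A_3(t_3-t_3')$. Also
\[ \frac1{U^2}\sum_{t_3,t_3'\le U}(t_3-t_3',q)^{1/2}\ll\frac{q^{1/2}}U+\tau(q)\la1.\]
Writing $\Gamma_{\mathbf l}:=\prod_i(l_i,q)(l_i',q)$, we get
\[ |Y(\mathbf n)|^2\la h\Big(\frac{V(k,q)\Gamma_{\mathbf l}}Q\Big)^{1/2}\frac1{U^2}\sum_{t_1,t_2\le U}|b_3(t_1,t_2)|^2,\]
and so by Cauchy--Schwarz in $\mathbf n$
\begin{equation}\label{Sl}
S_{\mathbf l}\la h^{1/2}\Big(\frac{V(k,q)}Q\Big)^{1/4}\Gamma_{\mathbf l}^{1/4}\Omega_{\mathbf l}^{1/2},\qquad\Omega_{\mathbf l}:=\frac1{XQ^2}\sum_{\mathbf n\in\mathcal B_2}|\omega_3(\mathbf n)|^2.
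\end{equation}
We have $\sum_{\mathbf l}\Gamma_{\mathbf l}\ll h^6\tau(q)^6$. By the divisor bound, for every $n$,
\begin{equation}\label{divisor}
\sum_{0<|l|<h}\ \sum_{0<d\le3Q}|f_3(n+ld)|^2\la\sum_{n'}|f_3(n')|^2\le X,
\end{equation}
and the same holds for $f_3'$. Therefore $\sum_{\mathbf l}\Omega_{\mathbf l}\la h^4X^2/Q^2=h^6$. Putting \eqref{Sl} into \eqref{open} and applying Cauchy--Schwarz in $\mathbf l$ proves \eqref{dual}.

\section{- \hspace{3mm}Proof of \eqref{split}}

For a function $\Phi(q,n)$ let $\Phi^*(n):=1_I(n)Q^{-1}\sum_{q\sim Q}\Phi(q,n)$. If $\Phi$ has period $q$ in $n$ and $u$ is supported on $I$ then
\begin{equation}\label{adjoint}
\langle\Phi F_u\rangle=\frac1X\sum_n\Phi^*(n)u(n).
\end{equation}
For such $u$, and for $n\in I$ and $q\sim Q$, we also have $F_u(q,n)=F'_u(q,n)+u(n)/h$. Let
\[ w:=|G|^2+\frac1T,\qquad w':=|F'_\beta-P|^2+\frac1T,\qquad W_0:=w^*,\qquad W:=(w')^*.\]
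For $n\in I$ the quantities $G$ and $F'_\beta-P$ differ by at most $1/h\le T^{-1/2}$, so there
\begin{equation}\label{ww}
w\asymp w',\qquad w-w'\ll w^{1/2}/h.
\end{equation}
From \eqref{G} and \eqref{adjoint},
\begin{equation}\label{W}
W\asymp W_0\la1,\qquad\|W\|_1\ll\|W_0\|_1\le\langle w\rangle\ll1/T.
\end{equation}

We choose $f$ to be the function supported on $I$ which minimises the strictly convex quadratic
\[ \frac1X\sum_{n\in I}\big(1+\lambda W_0(n)\big)|\beta(n)-f(n)|^2+\lambda h\,\langle w|F_f|^2\rangle.\]
Its value at $f=0$ is $\ll1+\lambda/T\ll1$. Since $\lambda h=HV$, the minimiser satisfies
\begin{equation}\label{f}
\big\|(1+\lambda W_0)^{1/2}(|\beta|+|f|)\big\|_2\ll1,\qquad\langle w|F_f|^2\rangle\ll\frac1{HV}.
\end{equation}
This gives the first line of \eqref{split}. By \eqref{adjoint}, the vanishing of the first variation says that on $I$
\[ (1+\lambda W_0)(\beta-f)=\lambda h(wF_f)^*=\lambda W_0f+g+z_0,\]
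where
\[ g:=\lambda h(w'F'_f)^*,\qquad z_0:=\lambda h\big((w-w')F'_f\big)^*.\]
So $z:=\beta-f-g$ satisfies
\begin{equation}\label{z}
z=\lambda W_0(2f-\beta)+z_0,\qquad\text{or equivalently}\qquad(1+2\lambda W_0)z=\lambda W_0(\beta-2g)+z_0.
\end{equation}

We begin with the bounds for $\|\cdot\|_*$. On $d\sim Q$ the monotone function $Q/d$ is a combination of phases $e(\theta'd)$ of weight $O(\log x)$, and $1_{r|d}$ is one of weight $1$. So by \eqref{P}, $P(d,n)$ is a combination of phases $e(\theta n+\theta'd)$ of weight $\la T$. Now
\[ w'=F'_\beta F'_{\overline\beta}-\overline PF'_\beta-PF'_{\overline\beta}+|P|^2+1/T,\]
and $\sum_n|f(n)|^2\ll X$ by \eqref{f}. Taking $f_3$ to be a constant multiple of $f$ in the case of $g$, and omitting factors $F'$ where necessary, we obtain
\[ \|g\|_*\la HVT^2,\qquad\|W\|_*\la T^2.\]

Next we bound $z$ pointwise. By Cauchy--Schwarz and the divisor bound, as in \eqref{divisor}, we have $(|F'_f|^2)^*(n)\la\|f\|_2^2\ll1$ for every $n$. So \eqref{ww} and Cauchy--Schwarz give
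\begin{equation}\label{z0}
z_0\la\lambda W^{1/2}.
\end{equation}
We have $t/(1+2t)\le t^{1/2}$ for $t\ge0$, and $\lambda\ge1$. The second form of \eqref{z} therefore gives
\begin{equation}\label{zpoint}
|z|\la(\lambda W)^{1/2}|g|+\lambda W^{1/2}.
\end{equation}
The third line of \eqref{split} is now proved.

The first form of \eqref{z}, with \eqref{W}, \eqref{f} and \eqref{z0}, gives
\[ \|z\|_2^2\la\lambda\big\|(\lambda W_0)^{1/2}(2f-\beta)\big\|_2^2+\lambda^2\|W\|_1\ll\lambda.\]
Hence $\|g\|_2^2=\|\beta-f-z\|_2^2\la\lambda$. Then \eqref{zpoint} and Cauchy--Schwarz give $\|z\|_1\la\lambda T^{-1/2}=V^{-1/2}$.

It remains to bound the mean square of $F_g-P=G-F_f-F_z$. From \eqref{G}, \eqref{f} and $w\ge1/T$,
\[ \langle|G|^2\rangle\ll\frac1T\le\frac1V,\qquad\langle|F_f|^2\rangle\ll\frac T{HV}\le\frac1V.\]
Finally, separating the terms $n=n'$ and using the divisor bound for the others,
\[ \langle|F_z|^2\rangle=\frac1{X^2}\sum_{q\sim Q}\ \sum_{n\equiv n'\,(q)}z(n)\overline{z(n')}\la\frac{\|z\|_2^2}h+\|z\|_1^2\la\frac\lambda T+\frac1V\ll\frac1V.\]
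So $\langle|F_g-P|^2\rangle\la1/V$, which completes the second line of \eqref{split}.

\end{document}
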